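# The Cayley–Hamilton Theorem has no Formal Inverse in Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a prime and let $n\ge 2$. We construct a ring of characteristic $p$ which satisfies the Cayley–Hamilton theorem for a homogeneous multiplicative polynomial law of degree $n$, but embeds in no ring of matrices, of any size, over a commutative ring. We then compare pseudocharacters with the invariants of representation schemes. For every split reductive group other than a torus and for every $p$, there are finite $p$-groups for which the comparison map is neither injective nor surjective, and no fixed power removes either defect. The proofs use ideas of W. Haboush [7] and Yu. Razmyslov [18].

## Introduction

Consider a homogeneous multiplicative polynomial law $D:R\to B$ of degree $n$, from a ring to a commutative ring. Building on work of Donkin and Zubkov, Vaccarino [22] proved that, for $R$ free, $D$ is the determinant of generic matrices followed by a homomorphism from their ring of invariants to $B$. One would like to know whether there are actual matrices behind $D$: is $D=\det\circ\rho$ for a representation $\rho$ over some commutative ring containing $B$?

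The question has two precise forms. The first concerns *Cayley–Hamilton algebras*, that is, algebras with such a law in which every element is a root of its characteristic polynomial. In characteristic zero, Procesi's formal inverse to the Cayley–Hamilton theorem [17] embeds each of them in $n\times n$ matrices over a commutative ring, compatibly with determinants. Whether this persists without denominators is known as the embedding problem (see [3, §1]). It fails even if one gives up both the determinant and the size of the matrices.

**Theorem A.** *Let $p$ be a prime and let $n\ge2$. There is a Cayley–Hamilton algebra of degree $n$ and characteristic $p$ which is not isomorphic to a subring of $M_N(B)$ for any $N$ and any commutative ring $B$. For each fixed $N$ there is a finite such algebra which embeds in no $M_N(B)$.*

For the second form, let $G$ be a split reductive group over $\mathbb Z$ and let $\Pi$ be a finitely generated group. Let $A_G(\Pi)$ be the coordinate ring of the scheme $\operatorname{Hom}(\Pi,G)$. Let $C_G(\Pi)$ be the ring representing the $G$-pseudocharacters of V. Lafforgue [12]. For $G=GL_n$ this is the ring $\Gamma_n(\mathbb Z\Pi)^{ab}$ representing the homogeneous multiplicative polynomial laws of degree $n$ on $\mathbb Z\Pi$, see [6]. There is a canonical map
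$$\nu:C_G(\Pi)\longrightarrow A_G(\Pi)^G .$$

**Theorem B.** *Suppose that $G$ is not a torus. For every prime $p$ and every $e\geq1$ there is a finite $p$-group $\Pi$ with the following properties.*

1. *There is $f\in\ker\nu$ such that $f^e\neq0$ in $\mathbb F_p\otimes C_G(\Pi)$.*
2. *There is $b\in A_G(\Pi)^G$ such that the class of $b^e$ in $\mathbb F_p\otimes A_G(\Pi)$ is not in the image of $C_G(\Pi)$.*
3. *There is a pseudocharacter of $\Pi$, with values in a finite local $\mathbb F_p$-algebra $B$, which comes from no representation over a commutative ring containing $B$. This remains true after inflation to any group mapping onto $\Pi$.*

**Corollary.** *For a nonzero commutative ring $K$, let $\nu_K:K\otimes C_G(\Pi)\to (K\otimes A_G(\Pi))^G$ be the canonical map. The following are equivalent:*

- *$\nu_K$ is injective for all finite groups;*
- *$\nu_K$ is surjective for all finite groups;*
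- *$\nu_K$ is bijective for all finitely generated groups;*
- *$G$ is a torus or $K$ contains $\mathbb Q$.*

Every finite $p$-group is a Galois group over $\mathbb Q$ [14, Ch. IX]. So (3) gives continuous pseudocharacters of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ which come from no representation, in every dimension $n\geq 2$ and for every $p$.

Residually multiplicity free laws do come from representations, by Bellaïche–Chenevier [1] and Chenevier [3]. Wang-Erickson [23, Theorem 2.20] for $GL_n$, and Emerson–Morel [6, Proposition 2.11] in general, proved that $\nu$ is an adequate homeomorphism. In characteristic $p$, this means that its kernel is nil and that every invariant has a power in its image. Theorem B shows that neither exponent can be bounded in terms of $G$ and $p$. Paškūnas and Quast [15], who treat generalised tori, expected that $\nu$ would not always be an isomorphism.

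The closest earlier result is due to J. Luo [13]. She found a law on the extraspecial group of order $32$ which comes from no representation, so a counterexample to injectivity was known at the prime $2$. Hochster, Jeffries, Pandey and Singh [9] proved the related fact that most classical rings of invariants are not pure subrings in positive characteristic. Rings which satisfy the identities of matrices but embed in no matrix ring go back to Small [20]. Procesi's theorem shows that in characteristic zero a determinant rules them out.

Our method is to divide a ring of invariants by the transfers from a large finite $p$-subgroup of $G$. Arbitrarily long products of a given invariant, taken in independent variables, survive in the quotient. On the other hand the quotient satisfies a new multilinear identity, and for actual matrices such an identity forces long products to vanish. The construction was suggested by the quotients of categories of tilting modules by Steinberg modules in [2], [4]. Additional multilinear identities in subvarieties of the variety of $2\times2$ matrices in characteristic $p$ were studied by Razmyslov [18] and Kemer [11].

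There are four sections after the conventions. The first recalls the definitions, and the second studies transfers. The third collects the constraints satisfied by actual representations. The fourth proves the theorems.

## §0 Conventions and Notations

Rings and their homomorphisms are unital unless we say otherwise. We put $k=\mathbb F_p$ and fix an algebraic closure $\bar k$.

Reductive groups are connected and split. Modules, invariants and centres are meant in the sense of group schemes. A *$G$-algebra* is a commutative algebra with a rational action of $G$. The group $G$ acts on $G^m$ by simultaneous conjugation.

If $H$ is an affine group scheme and $y\in H(R)$, we write $\mathfrak a(y)$ for the smallest ideal of $R$ modulo which $y=1$.

A *central polynomial* for $M_n(k)$ is a multilinear noncommutative polynomial $P$ over $k$, of positive degree, such that on $n\times n$ matrices $P=g\cdot1$ for a nonzero multilinear invariant $g$. We call $g$ the *value* of $P$. Placing smaller matrices in a corner shows that $P$ vanishes on $M_{n'}(k)$ for $n'<n$.

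## §1 Cayley–Hamilton Algebras and Pseudocharacters

**1.1** We refer to [3, §1] and [22] for polynomial laws and divided powers.

**Definition 1.1.1.** A *Cayley–Hamilton algebra of degree $n$* over a commutative ring $B$ is a $B$-algebra $E$, together with a homogeneous multiplicative $B$-polynomial law $D:E\to B$ of degree $n$, with the following property. For every commutative $B$-algebra $B'$, each $u\in E\otimes_BB'$ is a root of $D(t-u)\in B'[t]$.

**Lemma 1.1.2.** *Let $A$ be a $GL_n$-algebra over $k$. Put $C=A^{GL_n}$ and $T=(M_n(k)\otimes A)^{GL_n}$. For every ideal $I$ of $C$, the determinant makes $T/IT$ a Cayley–Hamilton algebra of degree $n$ over $C/I$.*

*Proof.* The determinant gives a homomorphism $\Gamma_n(T)\to A$, where divided powers are taken over $C$. Its image is spanned over $C$ by the coefficients of the polynomials $\det(\sum t_iu_i)$ with $u_i\in T$. These are invariant, so we have a law $T\to C$. The Cayley–Hamilton identity for $\sum t_iu_i$ holds in $M_n(A)[t_1,t_2,\dots]$, hence in $T[t_1,t_2,\dots]$. It therefore holds after every extension of scalars. Now extend scalars to $C/I$. ∎

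**1.2** The ring $C_G(\Pi)$ is generated by symbols $F(u_1,\dots,u_m)$, with $F\in\mathbb Z[G^m]^G$ and $u_i\in\Pi$. The relations say that $F\mapsto F(u_1,\dots,u_m)$ is a ring homomorphism and is compatible with the substitution of group words. A *pseudocharacter* with values in $B$ is a ring homomorphism $\Theta:C_G(\Pi)\to B$.

The map $\nu$ sends a symbol to the function $\rho\mapsto F(\rho(u_1),\dots,\rho(u_m))$. It is natural in $\Pi$. The algebra $k[G^m]$ has a good filtration [10, II.4.20–21], and consequently $k[G^m]^G=k\otimes\mathbb Z[G^m]^G$. Thus invariants defined over $k$ give symbols in $k\otimes C_G(\Pi)$.

The *kernel* of $\Theta$ is the set of $w\in\Pi$ such that
$$\Theta(F(u_1,\dots,u_m,w))=\Theta(F(u_1,\dots,u_m,1))$$
for all $m$, $F$ and $u_i$. Substituting words in $F$ shows that the kernel is a normal subgroup, and that $\Theta$ factors through the quotient of $\Pi$ by it.

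## §2 Transfers and Invariants of Matrices

**2.1** Let $G$ be a reductive group over $k$, and let $\Sigma$ be a finite $p$-subgroup of $G(\bar k)$.

**Definition 2.1.1.** An element of a $G$-module $W$ is a *$\Sigma$-transfer* if it equals $\sum_{\sigma\in\Sigma}\sigma w$ for some $w\in\bar k\otimes W$.

Maps of $G$-modules preserve transfers. If $A$ is a $G$-algebra, the $\Sigma$-transfers lying in $A^G$ form an ideal of $A^G$, which we denote by $I_\Sigma(A)$.

We shall use Higman's criterion: for a finite-dimensional module $X$, the identity of $X$ is a $\Sigma$-transfer in $\operatorname{End}(X)$ if and only if $\bar k\otimes X$ is projective over $\bar k\Sigma$. Since $\Sigma$ is a $p$-group, projective modules are free.

The following is the main step of Haboush's proof of geometric reductivity [7].

**Lemma 2.1.2.** *Let $W$ be a finite-dimensional $G$-module and let $0\ne f\in W^G$. There are a finite-dimensional $G$-module $X\neq0$ and a $G$-map $W\to\operatorname{End}(X)$ sending $f$ to $1$.*

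*Proof.* The centre of $G$ is diagonalizable. After projecting onto its invariants, we may suppose that $G$ is adjoint. Let $St$ be the Steinberg module of highest weight $(p^r-1)\rho$ for the simply connected cover, where $\rho$ is half the sum of the positive roots. It is simple, and it is both a Weyl module and an induced module [10, II.3.18].

For large $r$, the tensor identity and Kempf's vanishing theorem show that $St\otimes(W/kf)^*$ has a good filtration. By [10, II.4.13],
$$\operatorname{Ext}^1(W/kf,\operatorname{End}(St))=\operatorname{Ext}^1(St,St\otimes(W/kf)^*)=0 .$$
Hence $f\mapsto1$ extends to an equivariant map $W\to\operatorname{End}(St)$. Take for $X$ the $G$-module $\operatorname{End}(St)$, and compose with left multiplication. ∎

**Proposition 2.1.3.** *Let $W$ be a finite-dimensional $G$-module. There is an integer $t(W)$ with the following property. If $|\Sigma|>t(W)$, then for every $\mu\geq1$ and all nonzero $f_1,\dots,f_\mu\in W^G$, the element $f_1\otimes\dots\otimes f_\mu$ of $W^{\otimes\mu}$ is not a $\Sigma$-transfer.*

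*Proof.* The set $W^G$ is finite. Let $X$ be the tensor product of the modules which Lemma 2.1.2 attaches to its nonzero elements, and put $t(W)=\dim X$. For each nonzero $f\in W^G$ there is a $G$-map $\theta_f:W\to\operatorname{End}(X)$ with $\theta_f(f)=1$. The $G$-map
$$w_1\otimes\dots\otimes w_\mu\longmapsto\theta_{f_1}(w_1)\cdots\theta_{f_\mu}(w_\mu)$$
sends $f_1\otimes\dots\otimes f_\mu$ to $1$. If this tensor is a transfer, then $\bar k\otimes X$ is free over $\bar k\Sigma$. So $|\Sigma|\le\dim X$. ∎

It is essential in what follows that $t(W)$ does not depend on $\mu$.

**2.2** In the opposite direction, for a fixed $\Sigma$ there are nonzero multilinear invariants which are transfers.

**Proposition 2.2.1.** *Let $n\geq 2$ and let $q>1$ be a power of $p$. There is a central polynomial for $M_n(k)$ whose value is a $\Sigma$-transfer, in the module of multilinear forms, for every $p$-subgroup $\Sigma$ of $GL_n(\mathbb F_q)$.*

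*Proof.* Put $V=k^n$ and $j=(q-1)n(n-1)/2$. The Weyl module $St$ of highest weight $(q-1)(n-1,\dots,1,0)$ is simple, and it is projective for $GL_n(\mathbb F_q)$, see [21].

A tensor product of antisymmetrized tensors $e_1\wedge\dots\wedge e_i$ is a highest weight vector of that weight in $V^{\otimes j}$. Hence $St\subset V^{\otimes j}$, and in the same way $St^*\subset V^{*\otimes j}$. The identity of $St$ thus gives a nonzero invariant $g_0\in(V\otimes V^*)^{\otimes j}$. This is a multilinear invariant of $j$ matrices, and it is a transfer for all the groups $\Sigma$ in question. It suffices to multiply $g_0$ by nonzero multilinear invariants in new variables so as to obtain the value of a polynomial.

For this we use Razmyslov's construction [18]. Put
$$\Delta=\sum_{\sigma\in S_{n^2}}\operatorname{sgn}(\sigma)\operatorname{tr}(x_{\sigma1}y_1x_{\sigma2}y_2\cdots x_{\sigma(n^2)}y_{n^2}).$$
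Let the $x_i$ be the distinct matrix units, and let the $y_i$ be the matrix units which join them cyclically. Then $\Delta$ takes the value $1$, so $\Delta\ne0$.

For each $i$ write $\Delta=\operatorname{tr}(x_ix_i^*)$, where $x_i^*$ is a multilinear polynomial in the other variables. Since $\Delta$ is alternating in the $x_i$, we have $\operatorname{tr}(x_lx_i^*)=0$ for $l\neq i$. For generic matrices, the $x_i$ and the $x_i^*/\Delta$ are therefore dual bases for the trace form. It follows that
$$\sum_i x_izx_i^*=\Delta\operatorname{tr}(z)\cdot1. \tag{1}$$
So the product of a copy of $\Delta$ with the trace of a multilinear polynomial in other variables is the value of a polynomial. In particular this applies to a product of two copies of $\Delta$.

By [5], $g_0$ is a linear combination of the products of traces $\operatorname{tr}_\sigma$ attached to the cycle decompositions of permutations $\sigma$. Since the antisymmetrizer vanishes on $V^{\otimes(n+1)}$, we have
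$$\vartheta:=\sum_{\sigma\in S_{n+1}\ \mathrm{even}}\operatorname{tr}_\sigma=\sum_{\sigma\in S_{n+1}\ \mathrm{odd}}\operatorname{tr}_\sigma .$$
Moreover $\vartheta(e_{11},e_{11},e_{22},\dots,e_{nn})=1$, so $\vartheta\neq0$. For each term of $g_0$ choose the suitable one of these two expressions. This writes $g_0\vartheta$ as a linear combination of products of an even number of traces.

Choose an even $l\geq j+n+1$, and copies $\Delta_1,\dots,\Delta_l$ of $\Delta$ in new variables. In each term of $g_0\vartheta\Delta_1\cdots\Delta_l$, pair every trace coming from $g_0\vartheta$ with a copy of $\Delta$, and pair the remaining copies with each other. By (1), the result is the value of a central polynomial. ∎

## §3 Constraints on Representations

**3.1** We need a multilinear form of the Nullstellensatz. We say that a multilinear form *vanishes on* a submodule if it is zero whenever all its arguments lie in that submodule.

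**Lemma 3.1.1.** *Let $U$ be a finite-dimensional $k$-vector space. Let $\mathcal G$ and $\mathcal H$ be sets of multilinear forms on $U$ of positive degrees, with $\mathcal H$ finite. Suppose that $\mathcal H$ vanishes on every subspace of $\bar k\otimes U$ on which $\mathcal G$ vanishes.*

*Then there is an integer $c$ with the following property. Let $B$ be a commutative $k$-algebra, and let $S\subset B\otimes U$ be a submodule on which $\mathcal G$ vanishes. Then the ideal $\mathfrak j$ generated by the values of $\mathcal H$ on $S$ satisfies $\mathfrak j^c=0$.*

*Proof.* Let $\mathfrak d_r$ be the ideal generated by the coordinates of all $v_1\wedge\dots\wedge v_r$ with $v_i\in S$. Then $\mathfrak j\subset\mathfrak d_1$, and $\mathfrak d_r=0$ for $r>\dim U$. Let $a$ be the largest degree in $\mathcal H$. By induction on $r$, it suffices to find integers $c_r$, independent of $B$ and $S$, such that
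$$(\mathfrak d_r^{\,a}\,\mathfrak j)^{c_r}\subset\mathfrak d_{r+1}\qquad(1\le r\le\dim U).$$

We may suppose $\mathfrak d_{r+1}=0$. The minors of size $r+1$ of a generic matrix generate a radical ideal [8]. Consequently:

$(*)$ A polynomial identity over $k$ which holds for all tuples of rank at most $r$ in $\bar k\otimes U$ holds for all tuples in $S$.

For $\lambda$ in a basis of $\bigwedge^{r-1}U^*$, let $\iota_\lambda:\bigwedge^rU\to U$ be the contraction. If $\omega\neq0$ is decomposable over $\bar k$, the vectors $\iota_\lambda\omega$ span the corresponding subspace. Let $\mathcal G'$ be the set of multilinear forms
$$(\omega_1,\dots,\omega_l)\longmapsto F(\iota_{\lambda_1}\omega_1,\dots,\iota_{\lambda_l}\omega_l),\qquad F\in\mathcal G,$$
and define the finite set $\mathcal H'$ in the same way.

Setting all arguments equal turns these forms into homogeneous polynomials on $\bigwedge^rU$. On the cone of decomposable vectors, the polynomials from $\mathcal H'$ vanish at the common zeros of those from $\mathcal G'$. By the Nullstellensatz there is $c_r$ such that every product of $c_r$ polynomials from $\mathcal H'$ equals, on this cone, a homogeneous sum $\sum Q_iG_i$ with $G_i\in\mathcal G'$.

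Each $Q_i$ is obtained from some multilinear form by setting its arguments equal. After choosing such forms, both sides become multilinear forms in $\omega_1,\omega_2,\dots$. They agree whenever all the $\omega_i$ are multiples of one decomposable vector. By $(*)$, they agree whenever each $\omega_i$ is a wedge product of $r$ elements of $S$. For such arguments $\iota_\lambda\omega_i\in S$, so the side $\sum Q_iG_i$ is zero.

Let $S'$ be the submodule spanned by the elements $\iota_\lambda(v_1\wedge\dots\wedge v_r)$ with $v_i\in S$. We have shown that the ideal $\mathfrak j'$ generated by the values of $\mathcal H$ on $S'$ satisfies $\mathfrak j'^{\,c_r}=0$.

Finally, let $v,v_1,\dots,v_r\in S$ and put $\omega=v_1\wedge\dots\wedge v_r$. Contracting $v\wedge\omega=0$ with $\xi=\xi_1\wedge\dots\wedge\xi_r\in\bigwedge^rU^*$ gives
$$\langle\xi,\omega\rangle v=\sum_i\pm\,\xi_i(v)\,\iota_{\xi_1\wedge\cdots\widehat{\xi_i}\cdots\wedge\xi_r}\,\omega .$$
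Thus $\mathfrak d_rS\subset S'$, and $\mathfrak d_r^{\,a}\mathfrak j\subset\mathfrak j'$. ∎

**Proposition 3.1.2.** *Let $P$ and $h$ be central polynomials for $M_n(k)$, with $n\geq2$. For every $N$ there is $\mu$ with the following property. If $B$ is a commutative $k$-algebra and a subring $E\subset M_N(B)$ satisfies the identity $P=0$, then every product of $\mu$ values of $h$ on $E$ is zero.*

*Proof.* Take $U=M_N(k)$. Let $\mathcal G$ consist of the entries of all $P(u_1,\dots,u_m)$, where the $u_i$ are nonempty multilinear monomials in disjoint variables. Let $\mathcal H$ consist of the entries of the product of $N$ copies of $h$ in disjoint variables.

Suppose that $\mathcal G$ vanishes on a subspace of $M_N(\bar k)$. The possibly non-unital algebra generated by this subspace satisfies $P=0$. By Burnside's theorem, its composition factors on $\bar k^N$ have dimension less than $n$. The values of $h$ kill these factors, so a product of $N$ values is zero.

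Lemma 3.1.1 therefore applies. Take for $S$ the $B$-span of $E$, and put $\mu=Nc$. ∎

**3.2** In this paragraph $H$ is a simple adjoint group over $K=k$ or $K=\mathbb Q$, and $d\geq\dim H$. We write $\mathbf x=(x_1,\dots,x_d)$.

**Lemma 3.2.1.** *Let $\Omega\supset K$ be an uncountable algebraically closed field. Let $\Lambda$ be a finitely generated group, let $\mathbf x\in\Lambda^d$, and let $\mathfrak b$ be an $H$-stable ideal of $K[\operatorname{Hom}(\Lambda,H)]$. Suppose that $\mathfrak b$ vanishes at every $\rho:\Lambda\to H(\Omega)$ for which $\rho(\mathbf x)$ generates a Zariski dense subgroup. Then $c(\mathbf x)\,\mathfrak b^t=0$ for some $t\geq1$ and some nonzero $c\in K[H^d]^H$.*

*Proof.* We first check that the tuples generating dense subgroups are dense in $H^d(\Omega)$. The elements which generate a dense subgroup of a maximal torus are dense in $H(\Omega)$. Inside any nonempty open subset of $H^d$, choose the coordinates one at a time among such elements. Choose each outside the closed subgroup generated by its predecessors, as long as that subgroup is proper. These subgroups are connected, so their dimensions increase until they reach $\dim H$.

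Let $Z\subset H^d$ be the image, under $\rho\mapsto\rho(\mathbf x)$, of the open set where $\mathfrak b$ does not vanish. It is constructible and $H$-stable, and it contains no tuple generating a dense subgroup. Hence $\overline Z\neq H^d$, and some such tuple lies outside $\overline Z$.

This tuple lies in no proper parabolic subgroup, so its orbit is closed [19]. By geometric reductivity there is a nonzero invariant $c$ vanishing on $\overline Z$. We may take $c$ over $K$, since invariants commute with field extensions. Then $c(\mathbf x)\mathfrak b$ is nilpotent. Replace $c$ by a power. ∎

Let $\Lambda_s$ be the group generated by $x_1,\dots,x_d,y$ subject to two conditions: $y^{p^s}=1$, and the normal closure of $y$ is nilpotent of class at most $s$.

**Corollary 3.2.2.** *In the following statements $R$ ranges over all commutative $K$-algebras.*

1. *For each $s$ there are $t\geq1$ and $0\neq c\in K[H^d]^H$ such that $c(\mathbf x)\,\mathfrak a(y)^t=0$ whenever $\mathbf x,y$ in $H(R)$ satisfy the relations of $\Lambda_s$. If $K=\mathbb Q$, one can take $t=1$.*
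2. *There are $t\geq1$ and $0\neq c\in K[H^d]^H$ such that $c(\mathbf x)\,\mathfrak a(y_1)^t\,\mathfrak a(y_2)^t=0$ whenever $\mathbf x,y_1,y_2$ generate a subgroup of $H(R)$ in which the normal closures of $y_1$ and $y_2$ commute.*

*Proof.* A nontrivial normal subgroup of a dense subgroup of $H(\Omega)$ is dense. So it is not nilpotent, and two such subgroups do not commute. Apply Lemma 3.2.1 to the universal group in each case, with $\mathfrak b=\mathfrak a(y)$ and $\mathfrak b=\mathfrak a(y_1)\mathfrak a(y_2)$ respectively.

The relation $y^{p^s}=1$ gives $p^s\mathfrak a(y)\subset\mathfrak a(y)^2$. Over $\mathbb Q$ we therefore have $\mathfrak a(y)=\mathfrak a(y)^2$, and we can take $t=1$. ∎

**3.3** Let $G$ be a reductive group over $k$ which is not a torus. Let $\mathfrak g$ be its Lie algebra, and put $d=(\dim G)^2$.

We recall the structure of the Lie algebra of a simple adjoint group [16, Proposition 1.11]. It has a unique simple submodule, which is nontrivial and occurs only once as a composition factor. There is no other nontrivial factor, unless the group has a special isogeny (types $B$, $C$, $F_4$ for $p=2$, and $G_2$ for $p=3$). In that case there is exactly one more. It is the pullback of the simple submodule for the adjoint group which is the target of the isogeny.

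The nontrivial composition factors of $\mathfrak g$ are those of the Lie algebras of the simple factors of $G_{\rm ad}$. Among these simple factors and the targets of their special isogenies, choose a group $H$ whose simple submodule has the largest dimension. We obtain a surjection $G\to H$ such that:

- $\mathfrak h=\operatorname{Lie}H$ has a unique simple submodule $L$, and $L$ is not a composition factor of $\mathfrak h/L$;
- $n:=\dim L$ is at least $2$, and every composition factor of $\mathfrak g$ has dimension at most $n$.

Let $\mathcal E\subset\operatorname{End}(\mathfrak h)$ be the smallest linear subspace through which the morphism $\operatorname{Ad}$ factors. It is a subalgebra with the same submodules as $H$. By Burnside's theorem it maps onto $\operatorname{End}(L)$.

Let $\delta(\mathbf x)$ be the determinant of the vectors $\operatorname{Ad}x_1,\dots,\operatorname{Ad}x_{\dim\mathcal E}$ in a basis of $\mathcal E$. It is a nonzero function on $H^d$, and it is invariant because $H$ has no nontrivial characters. Cramer's rule gives
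$$\delta(\mathbf x)\,\mathcal E\subset\sum_i R\operatorname{Ad}x_i\qquad(\mathbf x\in H(R)^d). \tag{2}$$

We now turn a polynomial identity into a group relation. Let $P=\sum_{\sigma\in S_m}n_\sigma X_{\sigma1}\cdots X_{\sigma m}$ be a central polynomial for $M_n(k)$ with value $g$, and lift the $n_\sigma$ to integers. For elements $\mathbf u=(u_1,\dots,u_m)$ and $v$ of any group, put
$$w_{\mathbf u}(v)=\prod_{\sigma\in S_m}(u_{\sigma1}\cdots u_{\sigma m})\,v^{n_\sigma}\,(u_{\sigma1}\cdots u_{\sigma m})^{-1},$$
with the factors in a fixed order. We write $w_{\mathbf u}^i$ for the $i$-th iterate of the map $w_{\mathbf u}$. In an algebraic group, the differential of $w_{\mathbf u}$ at $v=1$ is
$$P(\operatorname{Ad}\mathbf u):=P(\operatorname{Ad}u_1,\dots,\operatorname{Ad}u_m).$$
For a module $L'$ of dimension $n$, we write $g_{L'}(\mathbf u)$ for $g$ evaluated at the matrices of the $u_i$ on $L'$.

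**Proposition 3.3.1.** *Let $R$ be a commutative $k$-algebra, let $\Lambda$ be a subgroup of $H(R)$, and let $\mathbf x_0,\dots,\mathbf x_m\in\Lambda^d$.*

1. *The product $\delta(\mathbf x_1)\cdots\delta(\mathbf x_m)$ lies in the ideal generated by the $g_L(\mathbf u)$ with $\mathbf u\in\Lambda^m$.*
2. *Let $y\in\Lambda$, and let $Q$ be a power of $p$. Suppose that $w^Q_{\mathbf u}(v)=1$ for all $\mathbf u\in\Lambda^m$ and all conjugates $v$ of $y$ in $\Lambda$. Then*
$$\big(\delta(\mathbf x_0)\cdots\delta(\mathbf x_m)\big)^Q\,\mathfrak a(y)\subset\mathfrak a(y)^2 .$$

*Proof.* (1) Choose $\varepsilon_1,\dots,\varepsilon_m\in\mathcal E$ with $g(\varepsilon_1|_L,\dots,\varepsilon_m|_L)=1$. Multiply $\varepsilon_i$ by $\delta(\mathbf x_i)$, apply (2), and expand by multilinearity.

(2) Put $\mathfrak a=\mathfrak a(y)$. Modulo $\mathfrak a^2$, the element $y$ corresponds to some $Y\in\mathfrak h\otimes\mathfrak a/\mathfrak a^2$, and the coordinates of $Y$ generate $\mathfrak a/\mathfrak a^2$. The hypothesis gives $P(\operatorname{Ad}\mathbf u)^Q\operatorname{Ad}(x)Y=0$ for all $x\in\Lambda$. By (2),
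$$\delta(\mathbf x_0)\,P(\operatorname{Ad}\mathbf u)^Q\,\varepsilon Y=0\qquad(\varepsilon\in\mathcal E).$$

Let $\mathcal E_0\subset\mathcal E$ be the annihilator of $\mathfrak h/L$. It does not kill $L$, since every simple $\mathcal E/\mathcal E_0$-module is a composition factor of the faithful module $\mathfrak h/L$. The common kernel of $\mathcal E_0$ in $\mathfrak h$ is thus a submodule not containing $L$, so it is zero.

For $\varepsilon\in\mathcal E_0$ we have $\varepsilon Y\in L\otimes\mathfrak a/\mathfrak a^2$, where $P(\operatorname{Ad}\mathbf u)$ acts as the scalar $g_L(\mathbf u)$. It follows that $\delta(\mathbf x_0)\,g_L(\mathbf u)^Q\,Y=0$ for all $\mathbf u$. Now raise the relation of part (1) to the power $Q$. ∎

## §4 Proof of the Main Results

**4.1 Proof of Theorem A.** Let $G=GL_n$ over $k$. Fix a central polynomial $h$ for $M_n(k)$, for instance the one in (1). Let $a$ be its degree and $f$ its value. Let $W$ be the quotient of $k[M_n^a]$ by the polynomials of degree greater than $na$. Then $f^n\neq0$ in $W$.

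Choose $q$ and a $p$-subgroup $\Sigma\subset GL_n(\mathbb F_q)$ with $|\Sigma|>t(W)$. Let $P$, with value $g$, be given by Proposition 2.2.1. For $1\le\mu\leq\infty$, put
$$A=W^{\otimes\mu},\qquad I=I_\Sigma(A),\qquad T=(M_n(k)\otimes A)^G,\qquad E_\mu=T/IT .$$
Here $W^{\otimes\infty}$ is the union of the finite tensor powers. By Lemma 1.1.2, $E_\mu$ is a Cayley–Hamilton algebra of degree $n$ over $A^G/I$. It is finite when $\mu$ is finite.

Evaluation of multilinear forms at $u_1,\dots,u_m\in T$ is a $G$-map to $A$. Hence $g(u_1,\dots,u_m)\in I$, and $E_\mu$ satisfies the identity $P=0$.

The generic matrices of the $i$-th tensor factor lie in $T$. On them $h$ takes the value $f_i\cdot1$, where $f_i$ is the copy of $f$ in that factor. For finite $j\le\mu$, the determinant of $f_1\cdots f_j\cdot1$ is $f_1^n\cdots f_j^n$. By Proposition 2.1.3, it does not lie in $I$. So $E_\mu$ contains a nonzero product of $j$ values of $h$.

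If $E_\mu$ embeds in $M_N(B)$, then $B$ is a $k$-algebra, and Proposition 3.1.2 bounds such $j$ in terms of $P$, $h$ and $N$. Neither $P$ nor $h$ depends on $\mu$. Thus $E_\infty$ embeds in no $M_N(B)$. For a given $N$, neither does $E_\mu$ when $\mu$ is finite and large. ∎

**4.2 Proof of Theorem B.** We keep the notation $H,L,n,d,\delta$ of 3.3, applied to $G_k$. Functions on powers of $H$ are also regarded as functions on powers of $G_k$.

Let $\mathfrak m\subset k[G]$ be the ideal of the identity, and put $J_s=k[G]/\mathfrak m^s$. We shall use three facts about the ring $k[G^d]\otimes J_s$.

- A nonzero function on $G_k^d\times G_k$ stays nonzero in this ring for large $s$.
- Nonzero elements of the domain $k[G^d]$ are not zero divisors in it.
- Its tautological points $\mathbf x,y$ satisfy the relations of $\Lambda_s$. Indeed, the congruence subgroup modulo $\mathfrak m$ has a central series of length less than $s$ whose quotients are $k$-vector spaces.

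*Step 1. A torsion invariant.* This step serves only to pass from $k$ to $\mathbb Z$ at the end.

Let $H_0$ be a simple factor of the adjoint group of $G_{\mathbb Q}$. On $H_0^d\times H_0$ consider the nonzero invariant $\ell_0(\mathbf x,y)=\operatorname{tr}\operatorname{Ad}(x_1y)-\operatorname{tr}\operatorname{Ad}(x_1)$. Pull it back to $G_{\mathbb Q}$, and rescale it so that it is integral and not divisible by $p$. Choose $s'$ such that $\ell_0^e\neq0$ in $k[G^d]\otimes J_{s'}$.

Take $c_0$ from Corollary 3.2.2(1) for $H_0$ and $s'$, and rescale it in the same way. Then $c_0\ell_0$ vanishes in $\mathbb Q\otimes A_G(\Lambda_{s'})$. Multiplying it by a suitable integer prime to $p$, we obtain $\tau\in\mathbb Z[G^{d+1}]^G$ and $a\geq1$ such that
$$p^a\tau=0\ \text{ in }A_G(\Lambda_{s'}),\qquad \tau^e\neq0\ \text{ in }k[G^d]\otimes J_{s'} . \tag{3}$$

*Step 2. The remaining choices.* We make them in the following order.

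1. Take $c_2$ and an exponent $q_0$ from Corollary 3.2.2(2) for $H$. We may suppose that $q_0$ is a power of $p$. Put $e'=2q_0p^ae$.
2. Let $\ell(\mathbf x,y)=\operatorname{tr}_L(x_1y)-\operatorname{tr}_L(x_1)$, which is nonzero by Burnside's theorem. Choose $s$ such that $\ell^{e'}\neq0$ in $k[G^d]\otimes J_s$.
3. Take $c_1$ and $t$ from Corollary 3.2.2(1) for $H$ and $s$. Choose a power $Q$ of $p$ with $Q\geq\dim J_s$.
4. Let $W_0$ be the quotient of $k[G^d]$ by a power of the ideal of $(1,\dots,1)$. Put $W_1=W_0\otimes J_{s'}$ and $W_2=W_0\otimes J_s$. Take the power so large that
$$\delta^{Qe'}\neq0\ \text{ in }W_0,\qquad\tau^e\neq0\ \text{ in }W_1,\qquad(c_1c_2\ell)^{e'}\neq0\ \text{ in }W_2 .$$
5. Choose a power $q$ of $p$ with $q>t(W_0\oplus W_1\oplus W_2)$. Pick one root subgroup of $G_k$ for each simple factor, and let $\Sigma\cong\mathbb F_q$ be the diagonal subgroup of their product. It injects into each simple factor of $G_{\rm ad}$. So it acts faithfully, by matrices over $\mathbb F_q$, on $L$ and on every nontrivial composition factor of $\mathfrak g$.
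6. Let $P$, of degree $m$ and with value $g$, be given by Proposition 2.2.1 for $n$ and $q$. Put $\mu=(m+1)t$.

*Step 3. The group.* Consider the finite local $G$-algebra
$$A=W_1\otimes W_2\otimes W_0^{\otimes\mu},$$
and put $I=I_\Sigma(A)$ and $B=A^G/I$. The factors of $A$ carry tautological points: $(\mathbf x',y')$ for $W_1$, $(\mathbf x_0,y)$ for $W_2$, and $\mathbf x_1,\dots,\mathbf x_\mu$ for the copies of $W_0$.

Let $\widetilde\Pi\subset G(A)$ be the group generated by all these points. It lies in the kernel of $G(A)\to G(k)$, so it is a finite $p$-group. Each of its elements is a $G$-equivariant homomorphism $k[G]\to A$. Hence the pseudocharacter of the inclusion $\widetilde\Pi\subset G(A)$ takes values in $A^G$.

Let $\Theta$ be its reduction modulo $I$, let $\mathcal N$ be the kernel of $\Theta$, and put $\Pi_1=\widetilde\Pi/\mathcal N$. Define the invariant
$$\varphi=c_1(\mathbf x_0)\,\ell(\mathbf x_0,y)\,\big(\delta(\mathbf x_1)\cdots\delta(\mathbf x_\mu)\big)^Q .$$
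From now on $\tau$ stands for $\tau(\mathbf x',y')$, and $c_2$ for $c_2(\mathbf x_0)$. By choices 4 and 5 and Proposition 2.1.3,
$$\tau^e(c_2\varphi)^{e'}\notin I. \tag{4}$$
On the other hand, let $L'$ be $L$ or a composition factor of $\mathfrak g$ of dimension $n$. Evaluation of multilinear forms is equivariant, so choices 5 and 6 give
$$g_{L'}(\mathbf u)\in I\qquad(\mathbf u\in\widetilde\Pi^m). \tag{5}$$

*Step 4. We have $w_{\mathbf u}^Q(v)\in\mathcal N$ for every $\mathbf u\in\widetilde\Pi^m$ and every conjugate $v$ of $y$ in $\widetilde\Pi$.*

The map $w_{\mathbf u}$ is an endomorphism of the $A$-scheme $G_A$ which fixes the identity. It induces an endomorphism $w^*$ of the free $A$-module $A\otimes\mathfrak m/\mathfrak m^s$, whose rank is less than $Q$. On the graded piece $A\otimes\mathfrak m^i/\mathfrak m^{i+1}=A\otimes\operatorname{Sym}^i\mathfrak g^*$, it acts as the $i$-th symmetric power of the transpose of $P(\operatorname{Ad}\mathbf u)$.

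On a composition factor $L'$ of $\mathfrak g$, the operator $P(\operatorname{Ad}\mathbf u)$ is zero if $\dim L'<n$, and is the scalar $g_{L'}(\mathbf u)$ if $\dim L'=n$. By (5), in a suitable basis it is triangular with diagonal entries in $I$. The same then holds for $w^*$. The Cayley–Hamilton theorem gives
$$(w^*)^Q=\sum_{i<Q}\alpha_i(w^*)^i,\qquad\alpha_i\in I. \tag{6}$$

Let $F$ be an invariant function, and let $\mathbf z$ be a tuple in $\widetilde\Pi$. Put
$$F_i=F(\mathbf z,w_{\mathbf u}^i(v))-F(\mathbf z,1)\in A^G .$$
Apply (6) to the class of $F(\mathbf z,\cdot)-F(\mathbf z,1)$ in $A\otimes\mathfrak m/\mathfrak m^s$, and evaluate at $v$. This is allowed because $\mathfrak a(v)^s=\mathfrak a(y)^s=0$. We get $F_Q=\sum_{i<Q}\alpha_iF_i\in I$, which proves the claim.

*Step 5. The function $\varphi$ vanishes on every homomorphism $\Pi_1\to H(R)$, where $R$ is a commutative $k$-algebra.*

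We use the same letters for the generators and their images in $H(R)$. By Step 4, Proposition 3.3.1(2) applies to the image of $\Pi_1$. Divide $\mathbf x_1,\dots,\mathbf x_\mu$ into $t$ sets of $m+1$ tuples, and apply the proposition to each set. This gives
$$\big(\delta(\mathbf x_1)\cdots\delta(\mathbf x_\mu)\big)^Q\,\mathfrak a(y)\subset\mathfrak a(y)^{t+1}.$$
The elements $\mathbf x_0,y$ satisfy the relations of $\Lambda_s$, so $c_1(\mathbf x_0)\,\mathfrak a(y)^t=0$. Since $\ell(\mathbf x_0,y)\in\mathfrak a(y)$, we obtain $\varphi=0$.

*Step 6. An additional invariant.* Let $\Pi_2=\widetilde\Pi\times_{\Pi_1}\widetilde\Pi$, and embed $\widetilde\Pi$ in it diagonally. The normal subgroups $\mathcal N_1=\mathcal N\times1$ and $\mathcal N_2=1\times\mathcal N$ commute, and $\Pi_2/\mathcal N_1\mathcal N_2=\Pi_1$.

Put $R=k\otimes A_G(\Pi_2)$. For $v\in\Pi_2$, let $\bar v$ be its image under $\Pi_2\to G(R)\to H(R)$. Define the $G$-stable ideals
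$$\mathfrak b_i=\sum_{v\in\mathcal N_i}\mathfrak a(\bar v)^{q_0}\qquad(i=1,2).$$
By choice 1, $c_2\mathfrak b_1\mathfrak b_2=0$. By Step 5, $\varphi$ lies in the sum of the ideals $\mathfrak a(\bar v)$ with $v\in\mathcal N_1\cup\mathcal N_2$. As $q_0$ is a power of $p$, we can write $\varphi^{q_0}=b_1+b_2$ with $b_i\in\mathfrak b_i$. Put
$$\beta=c_2\,\varphi^{q_0}\,b_1\in R .$$

This element is invariant. Indeed, for $\gamma\in G(\bar k)$, the element $\gamma b_1-b_1=b_2-\gamma b_2$ lies in $\bar k\otimes(\mathfrak b_1\cap\mathfrak b_2)$. It is therefore killed by $c_2\varphi^{q_0}=c_2(b_1+b_2)$.

The two projections give representations $\rho_1,\rho_2:\Pi_2\to\widetilde\Pi\subset G(A)$. The first is trivial on $\mathcal N_2$, and the second on $\mathcal N_1$. Therefore
$$\beta(\rho_1)=c_2\varphi^{2q_0},\qquad\beta(\rho_2)=0 .$$
By (4) and the definition of $e'$, the values of $\tau^e\beta^{p^ae}$ at $\rho_1$ and $\rho_2$ are different modulo $I$. But the pseudocharacters of $\rho_1$ and $\rho_2$ agree modulo $I$, since both are the inflation of $\Theta$ from $\Pi_1$. Hence
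$$\tau^e\beta^{p^ae}\ \text{ is not in the image of }C_G(\Pi_2)\to R. \tag{7}$$

*Step 7. Conclusion.* By (3), $p^a\tau=0$ in both $A_G(\Pi_1)$ and $A_G(\Pi_2)$.

Lift $\varphi$ to $\tilde\varphi\in C_G(\Pi_1)$, and put $f=\tau\tilde\varphi^{\,a}$. By Step 5, $\nu(\tilde\varphi)$ is divisible by $p$. Hence $\nu(f)=0$. By (4), $\Theta(f^e)\neq0$ in the $k$-algebra $B$. This proves assertion (1) for $\Pi_1$.

Lift $\beta$ to $\tilde\beta\in A_G(\Pi_2)$. Since $\tilde\beta$ is invariant modulo $p$, its $p^a$-th power is invariant modulo $p^a$. Hence $b=\tau\tilde\beta^{p^a}$ is invariant. By (7), it satisfies assertion (2) for $\Pi_2$.

Suppose that $\Theta$, inflated to a group mapping onto $\Pi_1$, comes from a representation over a commutative $B$-algebra $B'$. By (5), all the $g_L(\mathbf u)$ vanish for this representation. By Proposition 3.3.1(1), $\delta(\mathbf x_1)\cdots\delta(\mathbf x_m)$ maps to zero in $B'$. By (4), it is nonzero in $B$. So $B\to B'$ is not injective, which proves assertion (3) for $\Pi_1$.

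Finally, take $\Pi=\Pi_1\times\Pi_2$. Both factors are retracts of $\Pi$ and $\nu$ is natural, so $\Pi$ has all three properties. ∎

**4.3 Proof of the Corollary.** If $G$ is a torus, conjugation is trivial and pseudocharacters are just homomorphisms, so $\nu_K$ is bijective. If $K$ contains $\mathbb Q$, it is bijective by [6, Proposition 2.11] and flat base change.

In the remaining case, $K$ maps to a field of some characteristic $p>0$. Extending scalars from $k$ to this field preserves assertions (1) and (2) of Theorem B. Hence $1\otimes f$ is a nonzero element of $\ker\nu_K$, and $1\otimes b$ is an invariant outside the image of $\nu_K$. ∎

**Remark 4.3.1.** Take $G=GL_n$ with $n\geq2$, and $e=n$. In the universal Cayley–Hamilton algebra of $\Pi$ over $\mathbb Z$, defined in [3, §1], the element $f\cdot1$ is nonzero because its determinant is $f^n$. Every homomorphism to $n\times n$ matrices which preserves determinants kills it. So the embedding problem in the form given there has a negative answer in every degree $n\geq2$ and at every prime.
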